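\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}

\title{Linear Hashing with Fourth-Root Maximum Load}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear hashing is the textbook example of universal hashing, but it is not known how evenly it spreads a worst-case set of keys. For $n$ keys and $n$ bins, the best published bound on the expected maximum load is $n^{1/3+o(1)}$. It is due to Konyagin, Ruzsa and Schlag for a real multiplier, and to Knudsen for a modular one.

We prove the bound $n^{1/4+o(1)}$ for a random real multiplier and every set of $n$ integers. For keys less than $u$, the same bound follows for $((ax+b)\bmod p)\bmod n$ with any prime $p\ge un/2$, and for multiply-add-shift. The underlying moment estimate is optimal: for every $s\ge 8/3$, the worst-case $s$th moment of the maximum load under a real multiplier is $n^{s-2+o(1)}$.
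\end{abstract}

\section{Introduction}

Linear hashing multiplies a key by a random number and uses part of the product as the address of a bin. In the version of Carter and Wegman~\cite{CW}, key $x$ goes to bin $((ax+b)\bmod p)\bmod n$. Two keys collide with probability $O(1/n)$, so when $n$ keys are stored, each one expects to share its bin with $O(1)$ others. Much less is known about the \emph{maximum load}, the number of keys in the fullest bin, which determines the worst search time in hashing with chaining.

The same question arose in number theory. Given a set $X$ of $n$ integers, how evenly can a real dilate $aX$ be spread modulo~1? In particular, how many of its points must fall in some interval of length $1/n$? Montgomery~\cite{Mon} records this problem and attributes it to Koml\'os and Ruzsa. The exponent in the upper bound has been $1/3$ since 2000, and it has been open whether it can be lowered.

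\subsection{Previous results on the maximum load}

Counting colliding pairs gives expected maximum load $O(\sqrt n)$, and pairwise independence alone gives nothing better~\cite{ADMPT}. For real multipliers, Konyagin, Ruzsa and Schlag~\cite{KRS} obtained $n^{1/3+o(1)}$, building on work of Alon and Peres~\cite{AP}. For every prime $p\ge n$, Knudsen~\cite{Knu} showed that load $L$ has probability $O(n\log n/L^3)$ when $a\neq0$. This gives expectation $O((n\log n)^{1/3})$. His proof also covers multiply-shift.

Bakshi, Conway, Koml\'os, Kuszmaul and Westover~\cite{BCKKW}, and independently Zamir~\cite{Zam}, recently proved the lower bound $\exp(\Omega(\log n/\log\log n))$. Extending~\cite{Wes}, the first of these papers shows that the real and modular problems are equivalent for large~$p$. It also shows that an upper bound of $n^{o(1)}$ would imply the Kakeya conjecture for upper Minkowski dimension.

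Random linear maps over $\mathbb F_2$ have optimal maximum load~\cite{JKZ}. They form a different and much larger family, which we do not consider.

\subsection{Our results}

Let $X$ be any set of $n$ integers, and let $a$ be uniform in $[0,1)$. Let $M$ be the largest number of keys that multiplication by $a$ sends into one interval of length $1/n$, modulo~1. We prove in Theorem~\ref{thm:main} that
\[
\Pr\{M\ge L\}\le n^{o(1)}\Big(\frac{n}{L^4}\Big)^{2/3}
\qquad\text{and}\qquad
\Ex M\le n^{1/4+o(1)} .
\]
These bounds do not depend on the size of the keys. They determine the worst-case value of $\Ex M^s$ to be $n^{s-2+o(1)}$ for all $s\ge8/3$, where Knudsen's bound did so for $s\ge3$. We also determine the worst-case probability of load $L$ to be $L^{-2+o(1)}$ when $n^{1/2+\gamma}\le L\le n$, for any fixed $\gamma>0$.

For keys less than $u$, the bound $n^{1/4+o(1)}$ carries over to modular hashing with any modulus $p\ge un/2$. Up to a factor $O(\log u)$, it also holds for a random prime between $u$ and $2u$. For a \emph{fixed} prime close to $u$ we do not improve on Knudsen's bound. The true order of $\Ex M$ also remains open.

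Part of our argument resembles the analysis of linear probing by Pagh, Pagh and Ru\v zi\'c~\cite{PPR}. They charge an expensive operation to an interval that receives a constant factor more than its share of the keys, and they bound such intervals by a central moment. We charge a heavy bin to many overloaded intervals, each about $L$ times longer than a bin, under multiples of $a$. Only a third moment is available, but centering it gains a factor $L$ over a direct count of triples. The use of small prime multiples of $a$ comes from~\cite{Knu}.

This argument fails in one situation, which is the one behind the lower bound in~\cite{PPR}: the multiplier folds an arithmetic progression into a short interval. We must then show that $X$ cannot contain many points of progressions with many distinct differences. As in the work of Bourgain~\cite{Bou} and of Katz and Tao~\cite{KT} on the Kakeya problem, we use linear relations among three points of a progression. The keys may be sparse in their progressions, so the coefficients of these relations can be polynomially large. Lemmas~\ref{lem:triples} and~\ref{lem:energy} deal with this. The first shows that many such relations force large additive energy, and the second that many distinct differences force small additive energy.

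\subsection{Significance}

A maximum load of order $n^{1/4}$ is exactly what 4-wise independence guarantees~\cite{KS}. Linear hashing is not even 3-wise independent, yet with a large enough modulus it gives the same guarantee up to a factor $n^{o(1)}$. The usual parameters of Dietzfelbinger's multiply-add-shift scheme~\cite{Die} already satisfy our condition on the modulus. For the problem of Koml\'os and Ruzsa, we find that every set of $n$ integers has a dilate with at most $n^{1/4+o(1)}$ points in each interval of length $1/n$.

\section{Preliminaries}

\subsection{Notation and definitions}

We write $[k]=\{0,\dots,k-1\}$, $\T=\mathbb R/\Z$ and $e(\theta)=e^{2\pi i\theta}$. The representative of $\theta\in\T$ in $[-1/2,1/2)$ is $\langle\theta\rangle$, and $\|\theta\|=|\langle\theta\rangle|$. The exponent of a prime $p$ in an integer $d$ is $v_p(d)$, with $v_p(0)=\infty$.

We fix a set $X$ of $n$ integers, the \emph{keys}, and assume that $n$ is large. Probabilities refer to a uniform $a\in\T$ unless stated otherwise. The notation $A\lesssim B$ means that $A\le C_\epsilon n^\epsilon B$ for every $\epsilon>0$. The constant $C_\epsilon$ may depend on fixed parameters, but not on $X$. Thus the \emph{divisor bound} says that a positive integer of size $n^{O(1)}$ has $\lesssim1$ divisors. It does not apply to differences of keys, which may be arbitrarily large.

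A \emph{bucket} of $a$ is a set $B\subseteq X$ such that $aB$ lies in a closed interval $[\theta,\theta+1/n]$ of $\T$. Let $M=M(a)$ be the size of a largest bucket. For $x\in B$ define $\theta_x\in[0,1/n]$ by $ax=\theta+\theta_x$ in $\T$. Note that $\theta_y-\theta_x=\langle a(y-x)\rangle$. The bucket is \emph{collinear} if the points $(x,\theta_x)$ lie on one line in $\mathbb R^2$.

For a finite set $S$ of at least two integers, let $D(S)$ be the greatest common divisor of its differences. The \emph{length} of $S$ is
\[
\ell(S)=(\max S-\min S)/D(S).
\]
The \emph{energy} $\En(Y)$ of a finite set $Y$ is the number of solutions of $y_1-y_2=y_3-y_4$ in $Y$.

\subsection{Hash function families}\label{sec:families}

For keys in $[u]$ and uniform $a,b\in[p]$, we consider the functions
\begin{align}
x&\mapsto \big\lfloor n\cdot((ax+b)\bmod p)/p\big\rfloor, \label{eq:shift}\\
x&\mapsto ((ax+b)\bmod p)\bmod n. \label{eq:cw}
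\end{align}
In~\eqref{eq:shift} the modulus is any positive integer. When $u$, $n$ and $p\ge un/2$ are powers of two, this is multiply-add-shift. Each bin is a bucket of $a/p$.

In~\eqref{eq:cw} the modulus is a prime $p>n$. The keys in bin $c$ satisfy $ax+b\equiv c+nk\pmod p$ with $0\le k<p/n$. Multiplying by $n^{-1}$ modulo $p$ shows that they form a bucket of $a'/p$, where $a'=an^{-1}\bmod p$. For both families it therefore suffices to bound the average of $M$ over the multiples of $1/p$.

\subsection{Bounds for overloaded intervals and for products}

Two lemmas are used in the upper bounds. We prove them in Section~\ref{sec:proofs}. The first is analogous to the fourth moment bound for fully loaded intervals in~\cite{PPR}.

\begin{lemma}\label{lem:overloaded}
Let $1\le r\le n$ be an integer. Call a closed interval $I\subseteq\T$ of length $1/(2r)$ \emph{overloaded} if $ax\in I$ for at least $5n/r$ keys $x$. Let $Z(a)$ be the number of triples in $X^3$ that $a$ maps into a common overloaded interval. Then $\Ex Z\lesssim n^2/r$.
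\end{lemma}

Without the word ``overloaded'', the expectation would be at least of order $n^3/r^2$.

The second lemma is our substitute for the divisor bound. Part (iii) also follows from known estimates for GCD sums~\cite{DH,ABS}, but we need the finer statements (i) and (ii) as well.

\begin{lemma}\label{lem:products}
Let $\D$ be a set of at most $n^{O(1)}$ positive integers, and let $R\le n^{O(1)}$ be a positive integer. For all $d\in\D$ and $j\in\{1,\dots,R\}$ one can choose a positive divisor $q_d(j)$ of $j$ such that:
\begin{itemize}
\item[(i)] For each $d$, the function $q_d$ takes $\lesssim1$ values.
\item[(ii)] For all $y$ and $q$, there are $\lesssim1$ pairs $(d,j)$ with $dj=y$ and $q_d(j)=q$.
\end{itemize}
Moreover:
\begin{itemize}
\item[(iii)] Every $\rho:\D\to[0,\infty)$ satisfies
$\sum_{dj=d'j'}\rho(d)\rho(d')\lesssim R\sum_d\rho(d)^2$,
where the sum on the left is over $d,d'\in\D$ and $1\le j,j'\le R$.
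\end{itemize}
\end{lemma}

\section{Lower bound for consecutive keys}

We first record the standard example against which the upper bounds will be measured.

\begin{theorem}\label{thm:lower}
If $X=[n]$, then $\Pr\{M\ge L\}=\Omega(L^{-2})$ for every integer $2\le L\le n$. In particular, $\Ex M^s=\Omega(n^{s-2})$ for every $s>0$.
\end{theorem}

\begin{proof}
Let $i/D$ be a reduced fraction with $D\le n/L$. If $a$ is within $1/(nLD)$ of $i/D$, then $\{0,D,\dots,(L-1)D\}$ is a bucket. Two such fractions, with denominators $D$ and $D'$, are at distance at least
\[
\frac1{DD'}\ge\frac12\Big(\frac{L}{nD}+\frac{L}{nD'}\Big).
\]
So the corresponding intervals of multipliers are disjoint. Their total measure is $\sum_{D\le n/L}2\varphi(D)/(nLD)=\Omega(L^{-2})$, where $\varphi$ is Euler's function. The moment bound follows from the case $L=n$.
\end{proof}

\section{Buckets that are far from collinear}

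For a triple $\tau=(x,y,z)$ of distinct keys, define
\[
\Delta_\tau(a)=\frac{(z-x)\langle a(y-x)\rangle-(y-x)\langle a(z-x)\rangle}{\gcd(y-x,\,z-x)} .
\]
Three keys of a bucket are collinear exactly when $\Delta_\tau(a)=0$.

\begin{lemma}\label{lem:det}
$\Delta_\tau(a)$ is an integer. For every positive integer $Q$, it is a nonzero multiple of $Q$ with probability at most $2/Q$.
\end{lemma}

\begin{proof}
Let $g=\gcd(y-x,z-x)$, and write $y-x=gy'$ and $z-x=gz'$. Then $c=ga$ is uniform in $\T$. Represent it by a real number, and write $\langle cy'\rangle=cy'-k$ and $\langle cz'\rangle=cz'-l$ with $k,l\in\Z$. We get
\[
\Delta_\tau(a)=z'\langle cy'\rangle-y'\langle cz'\rangle=y'l-z'k .
\]
Since $y'$ and $z'$ are coprime, this integer determines $k$ modulo $y'$. It therefore confines $c$ to an interval of length $1/|y'|$, and likewise to one of length $1/|z'|$. Put $R=\max(|y'|,|z'|)$. Each value of $\Delta_\tau$ has probability at most $1/R$, and $|\Delta_\tau|\le R$. There are at most $2R/Q$ nonzero multiples of $Q$ in this range.
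\end{proof}

\begin{theorem}\label{thm:plane}
Let $n^{1/4}\le L\le n$ be an integer. Let $P$ be the probability that $a$ has a bucket of $L$ keys in which every collinear subset has fewer than $L/4$ keys. Then $P\lesssim n/L^4$.
\end{theorem}

\begin{proof}
Put $r=\lceil10n/L\rceil$ and $T=L/22$. Then $r\le n$, $T/n\le1/(2r)$ and $L/2\ge5n/r$. In this proof $t$ ranges over the primes in $(T/2,T]$. By Chebyshev's estimates, $\sum_t t\gtrsim L^2$.

Given $t$ and a triple $\tau=(x,y,z)$ of distinct keys, let $\nu=v_t(y-x)$. Let $A(\tau,t)$ be the set of multipliers $a$ with the following two properties:
\begin{itemize}
\item $\Delta_\tau(a)\neq0$;
\item $\tau$ lies in a bucket of at least $L/2$ keys that are all congruent modulo $t^\nu$.
\end{itemize}
We claim that for each $t$,
\begin{equation}\label{eq:many}
\sum_\tau\Pr A(\tau,t)\ge PL^3/8 .
\end{equation}
Take a bucket $B$ as in the statement and any $x\in B$. Sort the keys $w\in B$ by decreasing $v_t(w-x)$. At least $L/2$ keys $y\ne x$ have position at least $L/2$ in this order. For each of them, at least $L/2$ keys of $B$ are congruent to $x$ modulo $t^{v_t(y-x)}$. At least $L/4$ of those keys are not collinear with $x$ and $y$, and each can serve as $z$. This proves~\eqref{eq:many}.

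Next we enlarge each event by a factor $t$. Define
\[
A'(\tau,t)=\{a'\in\T : t^\nu a'=t^{\nu+1}a\text{ for some }a\in A(\tau,t)\}.
\]
The set $A(\tau,t)$ is invariant under adding $t^{-\nu}$, because its definition involves only products of $a$ with multiples of $t^\nu$. Hence $C=t^\nu A(\tau,t)$ has the same measure as $A(\tau,t)$. Every $c\in C$ satisfies $\|cd\|\le1/n$, where $d=(y-x)/t^\nu$ is coprime to $t$. If two distinct elements of $C$ differed by a multiple of $1/t$, we would get $1/t\le2/n$, which is false. So multiplication by $t$ is injective on $C$, and it multiplies the measure of $C$ by $t$. Finally, $A'(\tau,t)$ is the preimage of $tC$ under the measure-preserving map $a'\mapsto t^\nu a'$. Thus
\begin{equation}\label{eq:expand}
\Pr A'(\tau,t)=t\cdot\Pr A(\tau,t).
\end{equation}

Let $a'\in A'(\tau,t)$ correspond to $a\in A(\tau,t)$. Any two keys $w,w'$ of the bucket that witnesses $a\in A(\tau,t)$ satisfy $a'(w-w')=ta(w-w')$. This has two consequences. First, $a'$ maps that bucket into an interval of length $t/n\le1/(2r)$, so $\tau$ is counted by $Z(a')$ in Lemma~\ref{lem:overloaded}. Second, since $t/n<1/2$, we have $\Delta_\tau(a')=t\Delta_\tau(a)$, which is a nonzero multiple of $t$.

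Let $\omega_\tau(a')$ be the number of primes $t$ with $a'\in A'(\tau,t)$, and let $k=\lceil\log_2n\rceil$. Since $\sum_t1/t\le2$, Lemma~\ref{lem:det} gives
\[
\Pr\{\omega_\tau\ge k\}\le\sum_{t_1<\dots<t_k}\frac{2}{t_1\cdots t_k}\le\frac{2^{k+1}}{k!}\le n^{-4}.
\]
As $\omega_\tau\le n$, it follows that $\Ex\omega_\tau\le k\Pr\{\omega_\tau>0\}+n^{-3}$. We sum over $\tau$ and use \eqref{eq:many}, \eqref{eq:expand} and Lemma~\ref{lem:overloaded}:
\[
PL^5\lesssim\sum_t\sum_\tau\Pr A'(\tau,t)=\sum_\tau\Ex\omega_\tau\le k\,\Ex Z+1\lesssim n^2/r\le nL. \qedhere
\]
\end{proof}

\section{Collinear buckets}

A collinear bucket lies in an arithmetic progression that $a$ maps into a short interval. We first pass to a progression of polynomial length in which the keys do not concentrate on a subprogression. This step is modeled on the two-ends reduction of Wolff~\cite{Wol}.

Fix $0<\delta<1/100$. Call a set $S$ \emph{spread} if, for every positive integer $q$, at most $|S|^2q^{-\delta}$ pairs $x<y$ in $S$ have $y-x$ divisible by $qD(S)$.

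\begin{lemma}\label{lem:spread}
With probability $1-O(n^{-2})$, every collinear bucket $B$ with $|B|\ge n^{1/4}/4$ has a spread subset $S$ with $|S|\ge|B|n^{-5\delta}$, $\ell(S)\le n^4$ and
\begin{equation}\label{eq:fold}
\|aD(S)\|\le\frac1{n\ell(S)} .
\end{equation}
\end{lemma}

\begin{proof}
Inequality~\eqref{eq:fold} holds for every $S\subseteq B$ with at least two elements. To see this, let $\lambda$ be the slope of the line and represent $a$ by a real number. Then $(a-\lambda)(x-x')\in\Z$ for all $x,x'\in S$, so $(a-\lambda)D(S)\in\Z$. Also $|\lambda|D(S)\ell(S)\le1/n$.

We exclude two events. The first is that~\eqref{eq:fold} holds for some set of three keys of length more than $n^4$. It has probability at most $n^3\cdot2/n^5$.

For the second, let $d>0$ be a difference of two keys, and let
\[
I_d(a)=\{1\le i\le n^4:\ i\mid d,\ \|ad/i\|\le1/(ni)\}.
\]
If $i\in I_d(a)$, then $ad$ is within $1/n$ of an integer, and this integer is divisible by $i$. So given divisors $i_1,\dots,i_k$ of $d$, with least common multiple $m$, all lie in $I_d(a)$ with probability at most $2/(nm)$. Take $k=\lceil4/\delta\rceil$. By the divisor bound each $m\le n^{4k}$ arises from $\lesssim1$ tuples, so $\Ex|I_d|^k\lesssim1/n$. By Markov's inequality and a union bound, the event that $|I_d(a)|>n^\delta$ for some $d$ has probability $O(n^{-2})$.

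Suppose that neither event occurs. Let $x=\min B$, $y=\max B$ and $d=y-x$. For $z\in B$ put $i_z=\ell(\{x,y,z\})$, so that $D(\{x,y,z\})=d/i_z$. By~\eqref{eq:fold} we have $i_z\in I_d(a)$. Hence some value $i\le n^4$ is shared by a set $B'$ of at least $|B|n^{-\delta}$ keys. This set lies in $x+(d/i)\{0,\dots,i\}$, so all its subsets have length at most $n^4$.

Among the subsets of $B'$ with at least two elements, let $S$ maximize $|S|\ell(S)^{-\delta}$. Then $|S|\ge|B'|n^{-4\delta}$. Consider the elements of $S$ in one residue class modulo $qD(S)$. If there are two or more, they form a set of length at most $\ell(S)/q$, and by maximality there are at most $|S|q^{-\delta}$ of them. So $S$ is spread.
\end{proof}

\subsection{Triples and energy}

A dense subset of a progression contains many triples of small length. The proof is an averaging argument in the manner of Varnavides~\cite{Var}.

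\begin{lemma}\label{lem:average}
Let $S\subseteq[H]$ with $|S|\ge8$ and $H\le n^{O(1)}$, and let $h\ge8H/|S|$ be an integer. Then $\gtrsim|S|^2$ pairs $x<y$ in $S$ extend to a triple $x<y<z$ in $S$ of length at most $h$.
\end{lemma}

\begin{proof}
Let $1\le g\le|S|/8$ be an integer. Split $[H]$ into residue classes modulo $g$, and cut each class into blocks of $h$ consecutive members, the last block possibly shorter. There are at most $H/h+g\le|S|/4$ blocks. In each block, take every three successive elements of $S$. This gives at least $|S|-2\cdot|S|/4=|S|/2$ triples of length at most $h$, with distinct first pairs $(x,y)$. A given pair arises only for divisors $g$ of $y-x<H$, hence for $\lesssim1$ values of $g$.
\end{proof}

In the other direction, the number of such triples is limited by the energy. Although there are about $h^2$ shapes of triples, the energy term below carries only one factor $h$.

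\begin{lemma}\label{lem:triples}
Let $Y\subseteq X$ and $h\le n^{O(1)}$. The number of triples $x<y<z$ in $Y$ of length at most $h$ is
\[
\lesssim h\sqrt{n\,\En(Y)}+h^2n^{3/2}.
\]
\end{lemma}

\begin{proof}
For $y\in Y$, let $R(y)$ count the tuples $(x,z,i,k)$ with $x,z\in Y$, $0<i<k\le h$ and $ky=(k-i)x+iz$. The number of triples is at most $\sum_yR(y)\le(n\sum_yR(y)^2)^{1/2}$.

Eliminating $y$ shows that $\sum_yR(y)^2$ is at most the number of solutions of
\begin{equation}\label{eq:eliminate}
k'i\,z-ki'\,z'=k(k'-i')\,x'-k'(k-i)\,x
\end{equation}
with $x,z,x',z'\in Y$, $0<i<k\le h$ and $0<i'<k'\le h$. Let $F(\alpha,\beta)$ be the number of solutions of $\alpha(y_1-y_2)=\beta(y_3-y_4)$ in $Y$. Fix $i,k,i',k'$, and let $f(v)$ and $g(v)$ be the numbers of ways in which the left and right sides of~\eqref{eq:eliminate} take the value $v$. The number of solutions is then
\[
\sum_vf(v)g(v)\le\tfrac12\sum_v\big(f(v)^2+g(v)^2\big)
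=\tfrac12F(k'i,\,ki')+\tfrac12F\big(k'(k-i),\,k(k'-i')\big).
\]
The substitution $(i,i')\mapsto(k-i,k'-i')$ exchanges the last two terms. By the divisor bound, each pair $(\alpha,\beta)$ equals $(k'i,ki')$ for $\lesssim1$ choices of $i,k,i',k'$. Therefore
\[
\sum_yR(y)^2\lesssim\sum_{1\le\alpha,\beta\le h^2}F(\alpha,\beta).
\]
For $d>0$ let $\rho(d)$ be the number of pairs in $Y$ with difference $d$. Then $\sum_d\rho(d)^2\le\En(Y)$, and
\[
F(\alpha,\beta)=|Y|^2+2\sum_{\alpha d=\beta d'}\rho(d)\rho(d').
\]
Lemma~\ref{lem:products}(iii), with multipliers up to $h^2$, now gives $\sum_yR(y)^2\lesssim h^4n^2+h^2\En(Y)$.
\end{proof}

Finally, a set that is covered many times by progressions with distinct differences has small energy. Part (b) below is an arithmetic form of C\'ordoba's $L^2$ argument~\cite{Cor}.

\begin{lemma}\label{lem:energy}
Consider $N$ arithmetic progressions of $H$ integers each, with distinct positive differences, where $N,H\le n^{O(1)}$.
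\begin{itemize}
\item[(a)] If every element of $Y\subseteq X$ lies in at least $\beta N$ of them, then $\beta^2\En(Y)\lesssim n+n^2H/N$.
\item[(b)] If each of them contains at least $K$ keys, then $K^2\lesssim n+nH/N$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x_D$ be the first term of the progression with difference $D$. Put $w_D(x_D+iD)=1-|i|/(2H)$ for $|i|<2H$, and let $w_D$ vanish elsewhere on $\Z$. Then $w_D\ge1/2$ on the progression. Let $G=\frac1N\sum_Dw_D$, and write $\widehat G(\theta)=\sum_xG(x)e(x\theta)$. Since the Fej\'er kernel is nonnegative,
\[
|\widehat G(\theta)|\le W(\theta):=\frac1N\sum_D\sum_{|i|<2H}\Big(1-\frac{|i|}{2H}\Big)e(iD\theta).
\]
The constant term of $W$ is 1. By Parseval's identity and Lemma~\ref{lem:products}(iii),
\[
\int_\T(W-1)^2\le\frac2{N^2}\,\#\{(D,i,D',i'): iD=i'D',\ 0<i,i'<2H\}\lesssim\frac HN .
\]

In case (a) we have $\beta1_Y\le2G$ everywhere, and $|\widehat{1_Y}|\le n$. Hence
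\[
\beta^2\En(Y)=\beta^2\sum_x(1_Y*1_Y)(x)^2\le4\sum_x(1_Y*G)(x)^2\le4\int_\T|\widehat{1_Y}|^2W^2
\le8n+8n^2\int_\T(W-1)^2 .
\]
In case (b) we have $\sum_{x\in X}G(x)\ge K/2$. Hence $K^2/4\le n\sum_xG(x)^2\le n\int_\T W^2\lesssim n+nH/N$.
\end{proof}

\subsection{Analysis}

\begin{theorem}\label{thm:line}
Let $n^{1/4}\le L\le n$. The probability that $a$ has a collinear bucket of at least $L/4$ keys is $\lesssim(n/L^4)^{2/3}$. If $L\ge n^{1/2+\gamma}$ for a fixed $\gamma>0$, the probability is $\lesssim L^{-2}$.
\end{theorem}

\begin{proof}
Both bounds are at least $n^{-2}$, so we may ignore the exceptional event of Lemma~\ref{lem:spread}. There is then a spread set $S\subseteq X$ that satisfies~\eqref{eq:fold} and
\begin{equation}\label{eq:class}
H/2\le\ell(S)<H,\qquad K\le|S|<2K,
\end{equation}
where $H$ and $K$ are powers of two with $Ln^{-5\delta}/8\le K\le H\le2n^4$. There are $O(\log^2n)$ choices of $(H,K)$, so it is enough to treat one of them.

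Let $\D$ be the set of values $D(S)$ over all spread $S\subseteq X$ that satisfy~\eqref{eq:class}. This set does not depend on $a$, and we may assume that it is nonempty. Put $P=\min\{1,|\D|/(nH)\}$. For each $D$, the event $\|aD\|\le2/(nH)$ has probability $4/(nH)$. So the probability that we have to bound is at most $4P$.

Discard elements of $\D$, if necessary, so that $N=|\D|$ equals $PnH$. For each $D\in\D$ fix a spread set $S_D$ that satisfies~\eqref{eq:class} and has $D(S_D)=D$. It lies in a progression of $H$ terms with difference $D$.

\paragraph{Popular keys.}
Let $Y$ be the set of keys that belong to at least $NK/(4n)$ of the sets $S_D$. Lemma~\ref{lem:energy}(a), with $\beta=K/(4n)$, gives
\begin{equation}\label{eq:energy}
\En(Y)\lesssim\frac{n^2}{K^2}\Big(n+\frac nP\Big)\lesssim\frac{n^3}{K^2P}.
\end{equation}
The other keys contribute at most $NK/4$ to $\sum_D|S_D|$, so $\sum_D|S_D\cap Y|\ge3NK/4$. Since $|S_D|<2K$, at least $N/4$ values of $D$ have $|S_D\cap Y|\ge K/4$.

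\paragraph{Distinct triples.}
Put $h=32H/K$. Call a pair $x<y$ in $Y$ \emph{extendable} if it extends to a triple $x<y<z$ in $Y$ of length at most $h$. Length is invariant under translation and scaling. So for each of the values of $D$ just found, Lemma~\ref{lem:average} gives $\gtrsim K^2$ extendable pairs in $S_D$.

Different values of $D$ may give the same pair. To control this, apply Lemma~\ref{lem:products} to $\D$ with $R=H$. Call a pair $x<y$ in $S_D$ \emph{good for $D$} if $q_D((y-x)/D)\le n^\delta$. If the pair is not good, then $y-x$ is divisible by $qD$ for one of $\lesssim1$ values $q>n^\delta$, by part (i). Since $S_D$ is spread, there are $\lesssim K^2n^{-\delta^2}$ such pairs. For large $n$ this leaves $\gtrsim K^2$ extendable pairs that are good for $D$. By part (ii), any one pair is good for $\lesssim n^\delta$ values of $D$. The number of distinct extendable pairs is therefore
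\[
\gtrsim NK^2n^{-\delta}=PHK^2n^{1-\delta}.
\]

\paragraph{Comparing the counts.}
There are at most $n^2$ pairs, so
\begin{equation}\label{eq:pairs}
H\lesssim\frac{n^{1+\delta}}{PK^2}.
\end{equation}
Distinct extendable pairs extend to distinct triples. Lemma~\ref{lem:triples} and~\eqref{eq:energy} thus give
\[
PHK^2n^{1-\delta}\lesssim\frac HK\cdot\frac{n^2}{K\sqrt P}+\frac{H^2}{K^2}\,n^{3/2}.
\]
If the first term on the right is the larger, then $P^{3/2}\lesssim n^{1+\delta}/K^4$. Otherwise $P\lesssim Hn^{1/2+\delta}/K^4$, and~\eqref{eq:pairs} yields $P^2\lesssim n^{3/2+2\delta}/K^6$. As $P\le1$, this implies $P^{3/2}\le P^{4/3}\lesssim n^{1+2\delta}/K^4$. In both cases, the bound $K\ge Ln^{-5\delta}/8$ gives
\[
P\lesssim n^{15\delta}(n/L^4)^{2/3}.
\]
The first claim follows, because $\delta$ can be taken arbitrarily small.

For the second claim take $\delta\le\gamma/10$, so that $K^2\ge n^{1+\gamma}/64$. Lemma~\ref{lem:energy}(b) gives $K^2\lesssim n+1/P$. For large $n$ the term $n$ can be absorbed in the left side. Hence $P\lesssim K^{-2}\lesssim n^{10\delta}L^{-2}$.
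\end{proof}

\section{The maximum load}

\begin{theorem}\label{thm:main}
For every set $X$ of $n$ integers and every $1\le L\le n$,
\[
\Pr\{M\ge L\}\lesssim(n/L^4)^{2/3}.
\]
Consequently $\Ex M\lesssim n^{1/4}$, and $\Ex M^s\lesssim n^{s-2}$ for every $s\ge8/3$. If $L\ge n^{1/2+\gamma}$ for a fixed $\gamma>0$, then $\Pr\{M\ge L\}\lesssim L^{-2}$. The last two bounds are attained by $X=[n]$, up to a factor $n^{o(1)}$.
\end{theorem}

\begin{proof}
We may assume that $L$ is an integer and that $L\ge n^{1/4}$. A bucket of $L$ keys either has a collinear subset of at least $L/4$ keys or does not. Both tail bounds therefore follow from Theorems~\ref{thm:plane} and~\ref{thm:line}. Summing the first bound,
\[
\Ex M^{8/3}\le\frac83\sum_{L=1}^nL^{5/3}\Pr\{M\ge L\}\lesssim n^{2/3}\sum_{L=1}^n\frac1L\lesssim n^{2/3}.
\]
Jensen's inequality gives $\Ex M\lesssim n^{1/4}$, and $M\le n$ gives the higher moments. The last statement is Theorem~\ref{thm:lower}.
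\end{proof}

\begin{corollary}
Let $X\subseteq[u]$ have $n$ keys. If $p\ge un/2$, the families~\eqref{eq:shift} and~\eqref{eq:cw} have expected maximum load at most $n^{1/4+o(1)}$. If $p$ is a uniformly random prime in $(u,2u]$, their expected maximum load is at most $n^{1/4+o(1)}\log u$.
\end{corollary}

\begin{proof}
Changing the multiplier by at most $1/(un)$ moves the image of each key by at most $1/n$. Hence
\begin{equation}\label{eq:stable}
M(\alpha)\le3M(\alpha')\qquad\text{whenever }\|\alpha-\alpha'\|\le1/(un).
\end{equation}
If $p\ge un/2$, we average~\eqref{eq:stable} over the interval of length $1/p$ centered at $\alpha=a/p$. This gives $\frac1p\sum_{a\in[p]}M(a/p)\le3\,\Ex M$, and the first claim follows by Section~\ref{sec:families}.

For a random prime, the case $a=0$ contributes at most $n/u\le1$. Each other fraction $a/p$ has probability $O(u^{-2}\log u)$, and these fractions are at least $1/(4u^2)$ apart. So every point of $\T$ is within $1/(un)$ of $O(u/n)$ of them. Averaging~\eqref{eq:stable} over intervals of length $2/(un)$ shows that the sum of $M$ over these fractions is $O(un\cdot u/n)\,\Ex M=O(u^2)\,\Ex M$.
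\end{proof}

If the bound $\Ex M^s\lesssim n^{s-2}$ held for $s=2$, the expected maximum load would be $n^{o(1)}$. By~\cite{BCKKW}, that would imply the Kakeya conjecture for upper Minkowski dimension. To go below $s=8/3$ along our route, one would have to improve both Theorem~\ref{thm:plane} and Theorem~\ref{thm:line}.

\section{The proofs of Lemmas \ref{lem:overloaded} and \ref{lem:products}}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:products}]
We predict the prime factorization of $d\in\D$ one prime at a time, as in the halving algorithm of online learning~\cite{Lit}. For a prime $p$, consider the elements of $\D$ that have the same exponents as $d$ at all smaller primes. Let $g_p(d)$ be the most frequent exponent of $p$ among them, taking the smallest in case of a tie. Let $\Pi(d)$ be the set of primes with $v_p(d)\neq g_p(d)$. Each such prime reduces the set under consideration by at least half, so $|\Pi(d)|\le\log_2|\D|=O(\log n)$. Define $q_d(j)$ to be the largest divisor of $j$ whose prime factors all lie in $\Pi(d)$.

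(i) For any $\eta>0$, the number of integers up to $R$ with all prime factors in $\Pi(d)$ is at most
\[
R^\eta\prod_{p\in\Pi(d)}(1-p^{-\eta})^{-1}.
\]
All but $O_\eta(1)$ of the factors are at most $1+\eta$. The bound is thus $O_\eta(n^{O(\eta)})$.

(ii) Fix $y$ and $q$, and suppose that $dj=y$ and $q_d(j)=q$. Put $y'=y/q$ and $j'=j/q$. Then $dj'=y'$, and $j'$ has no prime factor in $\Pi(d)$. Call a prime $p$ a \emph{mismatch} if $v_p(y')\ne g_p(d)$. There are three kinds of primes:
\begin{itemize}
\item If $p\in\Pi(d)$, then $p$ is a mismatch and $v_p(d)=v_p(y')$.
\item If $p\mid j'$, then $p$ is a mismatch and $v_p(d)=g_p(d)$.
\item Otherwise $p$ is not a mismatch and $v_p(d)=g_p(d)$.
\end{itemize}
List the mismatches in increasing order, writing 0 for the first kind and 1 for the second. This word, together with $y'$, determines $d$. Indeed, the exponents of $d$ at the primes below $p$ determine $g_p(d)$. We can then tell whether $p$ is a mismatch, read the next letter if it is, and deduce $v_p(d)$.

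The word has length $O(\log n)$. It has $O(\log n/\log\log n)$ ones, since this bounds the number of distinct prime factors of $j'\le R$. There are $n^{o(1)}$ such words.

(iii) For a solution of $dj=d'j'$, write $q=q_d(j)$ and $q'=q_{d'}(j')$. Then
\[
2\rho(d)\rho(d')\le\rho(d)^2\,q/q'+\rho(d')^2\,q'/q .
\]
By symmetry it suffices to sum $\rho(d)^2q/q'$ over all solutions. For fixed $(d,j)$, part (ii) shows that the sum of $1/q'$ is $\lesssim\sum_{q'\le R}1/q'\lesssim1$. For fixed $d$, each value $q$ is taken by at most $R/q$ integers $j$. So part (i) gives $\sum_jq_d(j)\lesssim R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:overloaded}]
We smooth the load of an interval with the kernel
\[
\phi(\theta)=\frac1r\sum_{|j|<r}\Big(1-\frac{|j|}r\Big)e(j\theta)=\Big(\frac{\sin\pi r\theta}{r\sin\pi\theta}\Big)^2 .
\]
It is nonnegative, and it is at least $4/\pi^2>2/5$ when $\|\theta\|\le1/(2r)$. Let $a$ and $\theta$ be independent and uniform in $\T$. Put $\Lambda=\sum_{x\in X}\phi(ax-\theta)$ and $\mu=n/r$.

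Subtracting $\mu$ from $\Lambda$ removes exactly the terms with $j=0$. By orthogonality, $\Ex(\Lambda-\mu)^2\le2n/r$. In the same way, $\Ex(\Lambda-\mu)^3$ is at most $r^{-3}$ times the number of solutions of
\[
j_1+j_2+j_3=0,\qquad j_1x+j_2y+j_3z=0,\qquad 0<|j_1|,|j_2|,|j_3|<r,\qquad x,y,z\in X .
\]
Every solution has $j_1(x-z)=-j_2(y-z)$. At most $4r^2n$ solutions have $x=y=z$. In all others, both $x-z$ and $y-z$ are nonzero. For each $z$ there are $\lesssim rn$ of these, by Lemma~\ref{lem:products}(iii) with $\rho(d)\le2$ the number of keys at distance $d$ from $z$. Since $r\le n$, we obtain $\Ex(\Lambda-\mu)^3\lesssim n^2/r^2$.

For $v\ge-\mu$ we have $|v|^3\le v^3+2\mu v^2$. As $\Lambda\ge0$, it follows that
\[
\Ex|\Lambda-\mu|^3\lesssim n^2/r^2 .
\]

Now fix $a$, and suppose that it maps $(x,y,z)$ into an overloaded interval $I$. For every $\theta\in I$ we have $\Lambda\ge\frac25\cdot\frac{5n}r=2\mu$. For these $\theta$, the term $\phi(ax-\theta)\phi(ay-\theta)\phi(az-\theta)$ in the expansion of $\Lambda^3$ is at least $(2/5)^3$. Summing over the triples,
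\[
\frac{(2/5)^3}{2r}\,Z(a)\le\int_{\{\theta\,:\,\Lambda\ge2\mu\}}\Lambda^3\,d\theta\le8\int_\T|\Lambda-\mu|^3\,d\theta .
\]
Taking the expectation over $a$ gives $\Ex Z\lesssim n^2/r$.
\end{proof}

\end{document}
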